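\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rr}{\mathbb R}\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}\newcommand{\nn}{\mathbb N}
\newcommand{\ii}{\mathbb I}\newcommand{\BB}{\mathbf B}
\newcommand{\Ac}{\mathcal A}\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}\newcommand{\Wc}{\mathcal W}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\large THE RANGE OF THE GRAVITATIONAL ANOMALY IN DIMENSION ONE}
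\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

\begin{abstract}
For groups acting in dimension one, Gelfand-Fuchs cohomology provides a single anomaly, the Godbillon-Vey class. We prove that the corresponding map from Haefliger's classifying space to $K(\rr,3)$ has a homotopy section. Hence every real class of degree three, on any complex, is a Godbillon-Vey class, and the discontinuous invariants of Morita are surjective in all degrees, as he conjectured in 1985. The proof sums infinite series of small cycles inside the group of diffeomorphisms.
\end{abstract}

\vskip 0.5cm
\noindent{\bf MSC:} 57R32, 57S05, 55P62, 81T50\\

\noindent{\bf Keywords:} Godbillon-Vey class, group cohomology, classifying spaces, anomalies.

\section{Introduction}

In \cite{P}, Perrot used the index theorem of Connes-Moscovici \cite{CM} to describe gravitational anomalies as Gelfand-Fuchs classes in the equivariant cohomology of a discrete group of diffeomorphisms. He stressed that this cohomology differs from the Lie algebra cohomology of the BRS formalism, and checked on an explicit cycle that a conformal anomaly survives in it. One would like to know the whole range of such a class. Which cohomology classes occur as anomalies? Does the group impose constraints that the Lie algebra does not see?\\

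The first case is dimension one. The only Gelfand-Fuchs class is then the Godbillon-Vey class, the group-theoretic form of the Virasoro anomaly. It is a map from Haefliger's classifying space $\BB$ to $K(\rr,3)$, and it is an old conjecture that this map is a homotopy equivalence. Thurston \cite{T1} showed that it is onto on $H_3$. Kitano, Mitsumatsu and Morita \cite{KMM} recently obtained a splitting in that degree, valid even for analytic foliations. In higher degrees it induces the {\it discontinuous invariants}
$H_{3k}(\BB;\zz)\to\Lambda^k_{\qq}\rr$, which Morita \cite{Mo} conjectured to be surjective. Already for $k=2$ this concerns the existence of a foliation of $S^3\times S^3$ whose two Godbillon-Vey numbers have an irrational ratio. Tsuboi \cite{Ts} proved that for piecewise linear foliations the ratio is always rational, so hidden constraints do occur in nearby categories.\\

We show here that the smooth category has none: {\it the Godbillon-Vey map has a homotopy section}. This proves Morita's conjecture for every $k$, and the surjective half of the conjecture $\BB\simeq K(\rr,3)$. The injective half is not addressed, nor are the Gelfand-Fuchs classes of higher dimensions.

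The obstructions to a section are multilinear over $\qq$ and partly alternating in their real arguments. They vanish as soon as they are shown to be multilinear over $\rr$. This follows from binary expansions, because rapidly decreasing sequences of diffeomorphisms have infinite products. We organize these products by a condition modelled on the light solid modules of Clausen and Scholze \cite{CS}; Lemma 1 and the first half of Lemma 2 adapt arguments of theirs, but no result of that theory is used. The main difficulty is to make infinite products compatible with the juxtaposition of diffeomorphisms, to all orders of homotopy. It is solved in Theorem 3.\\

The plan is the following. Section 2 states the theorem and its consequences. Section 3 contains the homological algebra of summation, which is applied to diffeomorphism groups in section 4. In section 5 we extract a self-similar sequence of cycles from hyperbolic triangles, and build the section from it.

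\section{The anomaly in dimension one}

\subsection{The Godbillon-Vey class}

Let $\BB=B\overline\Gamma_1$ classify smooth co-oriented Haefliger structures of codimension one. When a discrete group $\Gamma$ acts on an oriented $1$-manifold $M$ preserving the orientation, the homotopy quotient $M_\Gamma$ maps to $\BB$. The characteristic map of \cite{P} factors through $H^*(\BB;\rr)$. Since $H^*(WSO_1)$ is spanned by $1$ and $u_1c_1$, it amounts to one map
\begin{equation}
gv:\BB\to K(\rr,3),
\end{equation}
where $\rr$ is discrete.

For an open interval $U$, let $G_U$ be the discrete group of compactly supported diffeomorphisms of $U$. A flat $G_U$-bundle over $X$ is a Haefliger structure on $X\times U$ which is standard near the ends of $U$. This gives Mather's map \cite{Ma,Se}
\begin{equation}\label{mather}
BG_U\to\Omega_U\BB
\end{equation}
to the space of loops parametrized by $U$. It is local in $U$, so it carries the juxtaposition of diffeomorphisms of disjoint subintervals to the concatenation of loops. On $H_2(G_U)$ the class $gv$ becomes a nonzero multiple of the Bott-Thurston cocycle \cite{Bo}
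\begin{equation}\label{bott}
c(f,g)=\int\log g'\;d\log(f\circ g)'.
\end{equation}

\subsection{The splitting theorem}

\begin{theorem}
There is a map $s:K(\rr,3)\to\BB$ such that $gv\circ s$ is homotopic to the identity.
\end{theorem}

The proof occupies sections 3 to 5. We first draw the consequences.

\begin{theorem}
\begin{itemize}
\item[i)] On any CW-complex $X$, every $\alpha\in H^3(X;\rr)$ is the Godbillon-Vey class of a smooth co-oriented Haefliger structure. If $X$ is a closed manifold, every co-oriented hyperplane field is homotopic to a smooth foliation with Godbillon-Vey class $\alpha$.
\item[ii)] For every $k$, Morita's homomorphism $H_{3k}(\BB;\zz)\to\Lambda^k_\qq\rr$ is split surjective.
\item[iii)] For every $q\ge4$, the space $H_q(\Diff_+(S^1);\qq)$ of the discrete group has the dimension of the continuum.
\end{itemize}
\end{theorem}

\pf For i), compose $\alpha:X\to K(\rr,3)$ with $s$ and apply Thurston's existence theorem \cite{T3}. For ii), Morita's homomorphism is $gv_*$, and $H_{3k}(K(\rr,3);\zz)=\Lambda^k_\qq\rr$.

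For iii), the homology of $\Diff_+(S^1)$ is the $S^1$-equivariant homology of the free loop space of $\BB$ \cite{T2}. The free loop space of $K(\rr,3)$ is an equivariant homotopy retract of the latter. Its rational homology is $\bigoplus S^b_\qq\rr\otimes\Lambda^a_\qq\rr$, in degrees $2b+3a$. The circle acts by the de Rham differential, which is exact in positive weight. So the equivariant homology contains the cokernel of this differential, which has the dimension of the continuum whenever $b\ge1$. The upper bound is the cardinality of the group. \eop

\subsection{Remark on Lie algebra cohomology}

In Gelfand-Fuchs cohomology the square of the anomaly is zero. In group cohomology one can form the class $\lambda\circ gv$ for every $\qq$-linear form $\lambda:\rr\to\mathbb C$, and Theorem 1 says that these classes generate a free exterior algebra. For $\Gamma=\Diff_+(\rr)$ the map $\rr_\Gamma\to\BB$ is a homology equivalence \cite{Se}. Connes' injective map $\Phi$ \cite[III.2.$\delta$]{C} therefore embeds this whole algebra in the periodic cyclic cohomology of $C_c^\infty(\rr)\rtimes\Gamma$.

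The foliations of Theorem 2 cannot depend smoothly on $\alpha$, because the product of $gv$ with its derivative vanishes in any smooth family \cite{K}. This is why binary expansions appear below.

\section{Families and summation}

\subsection{Weighted sets}

A {\it weighted set} is a set $I$, of cardinality at most the continuum, with a function $w:I\to\nn$. A morphism $f:J\to I$ is a map for which $(1+w\circ f)/(1+w)$ is bounded above and below by positive constants. Call this category $\Wc$. It contains the point $*$ and the set $\nn$ with $w(n)=n$. The product $I\times\nn$ gets the weight $w(i)+n$. Any other set mapping to $I$ gets the pulled-back weight, unless stated otherwise. A real family $(a_i)_{i\in I}$ is {\it rapid} if $(1+w)^ka$ is bounded for all $k$. In all $O$-estimates the constants are uniform over the index set.

A {\it sheaf} is a presheaf on $\Wc$ taking finite disjoint unions to products. A sequence of abelian sheaves is exact if and only if it is exact at every $I$. Thus representable sheaves generate projectives, and $\Ext^*(A,F)$ for a presheaf $A$ and a sheaf $F$ depends only on the sheafification of $A$. Tensor products will be sheafified.

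Put $F^\nn(I)=F(I\times\nn)$. We have the evaluation $\ev_0:F^\nn\to F$ and the shift $S:F^\nn\to F^\nn$, $(Sy)_n=y_{n+1}$. We call $F$ {\it summable} if $1-S$ is an isomorphism. The sheaf $\Rc$ of rapid real families is summable, with inverse given by tail sums. If $F$ is summable, so is its sheaf of germs
\begin{equation}
\bar F(I)=\varinjlim_v F(\{w\ge v\}),
\end{equation}
because $S$ is locally nilpotent on the kernel of $F^\nn\to\bar F^\nn$.

\begin{lemma}
Suppose that $A$ admits a map $\phi:A\to A^\nn$ with $\ev_0\phi=\id$ and $S\phi=\phi$. Then $\Ext^*(A,F)=0$ for every summable $F$.
\end{lemma}

\pf The functor $A\mapsto A^\nn$ is exact. For $e\in\Ext^p(A,F)$, the class $e^\nn\circ\phi\in\Ext^p(A,F^\nn)$ is killed by the isomorphism $1-S$. So it vanishes, and so does its image $e$ under $\ev_0$. \eop

\subsection{Exponentially decreasing families}

Let $V(I)$ be the $\qq$-vector space of real families which are $O(e^{-cw})$ for some $c>0$. In particular $V(*)=\rr$. Write $S_\lambda$ for the Schur functor over $\qq$ of a partition $\lambda$.

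\begin{lemma}
Let $F$ be summable.
\begin{itemize}
\item[i)] $\Ext^*(V,F)$ is the cohomology of the two-term complex $1-2S:F(\nn)\to F(\nn)$. A homomorphism corresponds to its value on $(2^{-n})_n$.
\item[ii)] $\Ext^*(S_\lambda V,F)=0$ if $\lambda$ has more than one row.
\end{itemize}
\end{lemma}

\pf Let $V_0\subset V$ be the subsheaf of groups generated by $(2^{-n})_n\in V(\nn)$. A section of $V$ of the form $d\,2^{-l}$, with $d$ a bounded integer and $l$ an integer bounded above by $O(1+w)$, lies in $V_0$.

The sheaf $V_0$ is the quotient of the projective $\zz[\nn]$ by the relations $[l]=2[l+1]$. Indeed, suppose $\sum d_a2^{-l_a}=0$ with $\sum|d_a|\le C$. Cut the set of exponents at all gaps larger than $\log_2C$. Each cluster then has sum zero and bounded diameter, so the relation is a bounded combination of the given ones. The map $[l]\mapsto[l]-2[l+1]$ is injective, so we have a projective resolution of $V_0$.

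Next consider $A=(V/V_0)\otimes V_2\otimes\dots\otimes V_k$, where $k\geq1$ and each $V_b$ is $V$ or $V_0$. Let $r_s(a)$ be the difference between $a$ and a nearest multiple of $2^{-s}$. Define
\begin{equation}
\phi(a\otimes v_2\otimes\dots\otimes v_k)_n=2^{(k-1)n}r_{kn}(a)\otimes2^{-n}v_2\otimes\dots\otimes2^{-n}v_k .
\end{equation}
The first factor is bounded by $2^{-n}$ and by $2^{(k-1)n}|a|$, hence by $2^{-n/2}|a|^{1/2k}$. So it is a section of $V^\nn$. It lies in $V_0^\nn$ when $a$ is a generator of $V_0$. Its failure to be additive in $a$ is a section of $V^\nn$ of the form $d\,2^{-n}$ with $d$ a bounded integer. The same holds for the difference $2^{(k-1)n}(r_{kn}(a)-r_{k(n+1)}(a))$. Hence $\phi:A\to A^\nn$ is well defined and $S\phi=\phi$. Also $a-r_0(a)\in V_0$, so $\ev_0\phi=\id$. By Lemma 1, the inclusion $V_0^{\otimes k}\subset V^{\otimes k}$ is an isomorphism on $\Ext^*(-,F)$. This proves i).

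The sheaf $V_0^{\otimes k}$ has generators $[\mathbf l]=2^{-l_1}\otimes\dots\otimes2^{-l_k}$, with the relations $[\mathbf l]=2[\mathbf l+e_b]$. Let $\Delta$ be the subsheaf generated by those with all $l_b$ equal. For a real vector $x$ with integral sum put $[x]=2^{\sum\lceil x_b\rceil-\sum x_b}\,[\lceil x\rceil]$. If $x-x'$ is bounded, then $[x]=2^{\sum x'_b-\sum x_b}[x']$. Write $\mathbf l=\bar l\,\mathbf 1+u$ with $\sum u_b=0$, and set
\begin{equation}
\phi[\mathbf l]_n=\big[\,\bar l\,\mathbf 1+(1-n/\|u\|)u\,\big]\quad\mbox{if }n<\|u\|,\qquad\phi[\mathbf l]_n=0\quad\mbox{otherwise.}
\end{equation}
The exponents are comparable to $w+n$, depend in a Lipschitz way on $(\mathbf l,n)$, and have the same sum as $\mathbf l$. When $n-\|u\|$ is bounded, the value lies in $\Delta$. So $\phi$ is well defined on $V_0^{\otimes k}/\Delta$ and satisfies Lemma 1. Therefore $\Ext^*(V^{\otimes k},F)=\Ext^*(\Delta,F)$, on which the symmetric group acts trivially. This proves ii). \eop

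\subsection{Long homotopies}

We work with presheaves of spaces in the homotopy-coherent sense; homotopy groups are taken at each $I$. For a function $N=O(1+w)$ on $I$, put $I[0,N]=\{(i,l):0\le l\le N(i)\}$, and define $I[0,N)$ similarly. Let $\ii_N\to I$ be the family of segments with vertices $I[0,N]$ and edges $I[0,N)$. A sheaf of spaces $X$ is {\it local} if $X(I)\to\Map(\ii_N,X)$ is always an equivalence. If $X$ is simply connected, this means that for each homotopy sheaf $F$ the sequence
\begin{equation}\label{seg}
0\to F(I)\to F(I[0,N])\xrightarrow{\ 1-S\ }F(I[0,N))\to0
\end{equation}
is exact. There is then a natural finite summation
\begin{equation}\label{sum}
\Sigma:F(I[0,N))\to F(I),\qquad\Sigma(y_l-y_{l+1})=y_0-y_N .
\end{equation}
A summable $F$ satisfies (\ref{seg}). Indeed $F(I[0,N))$ is the kernel of the surjection $S^N:F^\nn(I)\to F^\nn(I)$, so $1-S$ is bijective on it.

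Let $L$ be the localization functor onto local sheaves. The maps $\ii_N\to I$ are stable under base change, so $L$ commutes with restriction to a slice $\Wc/I$. There it suffices to invert the single segment $\ii=\ii_{1+w}$, since any other is a retract of a bounded concatenation of copies of it. With the multiplication $\min$, $\ii$ is an interval in the sense of \cite[\S2.3]{MV}. Hence $L$ is obtained by iterating the functor $X\mapsto|X^{\ii^\bullet}|$. The realizations are computed objectwise, and $\ii^k$ is a finite colimit of representables. From this formula we read off three facts.
\begin{itemize}
\item[(L1)] $LX(*)=X(*)$.
\item[(L2)] $L$ preserves finite products and filtered colimits. On $\Wc/I$ it commutes with the functor $X\mapsto X(-\times_II')$, for every $I'\to I$.
\item[(L3)] If $X$ is simply connected, so is $LX$. (The term $X^{\ii^0}$ is simply connected and $X^{\ii}$ is connected.)
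\end{itemize}

\section{Families of diffeomorphisms}

\subsection{Perfectness}

A family of diffeomorphisms $(g_i)$ is {\it rapid} if $\|g_i^{\pm1}-\id\|_{C^r}$ is rapid for every $r$. Let $\Dc_U(I)$ be the group of rapid families supported in a common compact subset of $U$, and put $\Dc=\Dc_{(-1,1)}$. Let $\Hc(I)$ and $\Sc(I)$ be the groups of rapid families in $\Diff_+(\rr/\zz)$ and in $PSL_2(\rr)$. A bar denotes germs, as before.

A {\it depth} is a function $m:I\to\nn$ such that $2^{-m}$ is rapid and $m=o(w)$ as $w\to\infty$, with $m$ bounded on sets of bounded weight. Let $\Dc^m\subset\Dc$ be the subsheaf on $\Wc/I$ of families all of whose norms are $O(2^{-km})$ for every $k$. It is the group $\Dc$ for the weight $2^m$. By the diagonal argument $\Dc$ is the union of the $\Dc^m$, and this union is countably directed. The depths which are non-decreasing functions of $w$ are cofinal in it.

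\begin{lemma}
The groups $\bar\Sc(I)$, $\bar\Hc(I)$ and $\Dc_U(I)$ are perfect.
\end{lemma}

\pf Let $h^t$ be a fixed flow. We claim that conjugation by $h^1$ is trivial on the abelianization of any of these groups. Given $u$, take $N=2^m$ with $u$ rapid for the weight $N$. Put $u_j=h^{j/N}uh^{-j/N}$ and $v=u_0\cdots u_{N-1}$. Then $v$ and $h^{1/N}$ are rapid, and
\begin{equation}
u\cdot h^{1/N}vh^{-1/N}=v\cdot h^1uh^{-1},
\end{equation}
which proves the claim.

A rapid unipotent family in a fixed direction is conjugate to its square by a fixed element. Such families generate $\bar\Sc(I)$, so this group is perfect. In particular rapid rotations are trivial in $H_1(\bar\Hc(I))$.

Fix a Diophantine rotation $R_\alpha$. By the theorem of Herman and Sergeraert \cite{He,HT} there is a smooth map $f\mapsto(\lambda,g)$, defined near the identity and sending it to $(0,\id)$, such that $f=R_\lambda\,gR_\alpha g^{-1}R_\alpha^{-1}$. A smooth map sends rapid families to rapid families. So $\bar\Hc(I)$ is perfect.

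Let $E\subset\bar\Dc_\rr(I)$ consist of the families which agree, on some fixed neighbourhood of $[0,1]$, with the small lift of an element of $\bar\Hc(I)$. We have an extension
\begin{equation}\label{ext}
1\to\bar\Dc_{(-\infty,0)}(I)\times\bar\Dc_{(1,\infty)}(I)\to E\to\bar\Hc(I)\to1 .
\end{equation}
Let $i_1:E\to\bar\Dc_\rr(I)$ be the inclusion. Let $i_0$ be the homomorphism which removes one period: $i_0(g)(x)=g(x)$ for $x\le0$, and $i_0(g)(x)=g(x+1)-1$ for $x\ge0$. By the claim, $i_{1*}-i_{0*}$ kills the image in $H_1(E)$ of the kernel of (\ref{ext}). So it factors through $H_1(\bar\Hc(I))=0$. But it sends a family supported in $(0,1)$ to its own class. Every family is conjugate to one of these, so $\bar\Dc_\rr(I)$ is perfect.

It remains to treat a family $(g_i)$ of bounded weight. Put $g_{i,t}=\id+t(g_i-\id)$. The family $g_{i,t+2^{-n}}\,g_{i,t}^{-1}$, indexed by $(i,t,n)$ with weight $n$, is rapid. So it is a product of commutators for $n$ large. Fix such an $n$ and multiply over $t\in2^{-n}\zz\cap[0,1)$. Finally $\Dc_U\cong\Dc_\rr$. \eop

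Plus constructions of these groups are therefore simply connected. We shall often use two facts. Inner automorphisms act trivially on their homotopy groups. And if two homomorphisms $f,f'$ have commuting images, then $(ff')_*=f_*+f'_*$ on homotopy groups.

\subsection{Infinite products}

Let $\Gc\subset\Dc$ consist of the families supported in $[-\eta,\eta]$ for some rapid $\eta$. Let $a_0$ denote conjugation by $x\mapsto x/2$. Then $\Gc$ is the directed union of the perfect groups $\Gc_m=a_0^m\Dc^m$. Put
\begin{equation}
Y=B\Gc^+ .
\end{equation}
On a set of bounded weight, any finitely generated subgroup of $\Dc_U$ can be conjugated into $\Dc_{U'}$, for $U'\subset U$, while fixing a given compact subset of $U'$. Hence changing $m$ on such a set does not change the homology of $\Gc_m$, nor $B\Gc_m^+$. Thus we may always assume that $\eta=2^{-m}$ is smaller than a prescribed constant.

\begin{lemma}
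The sheaves $\pi_qY$ are summable, and $a_0$ acts trivially on them. In particular $Y$ is local.
\end{lemma}

\pf Any finite number of classes and homotopies come from one $\Gc_m$, where $\eta=2^{-m}$ is a non-increasing function of the weight $v$. Choose a rapid $\ell(v)\le1/4$ such that $\eta=O(\ell^k)$ for all $k$. We may assume $\eta\le\ell^2/4$. Let $\chi$ be a cut-off function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. If $\xi$ is a polynomial vector field of bounded degree with coefficients $O(\ell^k)$ for all $k$, then the time-one map of $\chi(x/\ell)\xi$ belongs to $\Gc$. In the same way, a rapid translation of a rapid interval inside $(-3/4,3/4)$ is induced by an element of $\Gc$.

{\it Surjectivity of $1-S$.} Put $x(v)=\sum_{u\ge v}3\eta(u)$, which we may assume less than $1/2$. For $g\in\Gc_m(I\times\nn)$, let $g'_{i,n}$ be the translate of $g_{i,n}$ by $x(w(i)+n)$. For fixed $i$ these have disjoint supports, and their $C^r$-norms tend to $0$ rapidly. So $\Theta(g)_{i,n}=\prod_{k\ge n}g'_{i,k}$ defines a homomorphism to $\Gc(I\times\nn)$. We have $\Theta(g)=g'\cdot S\Theta(g)$ with commuting factors, and $g\mapsto g'$ is inner. Hence $\Theta_*y=y+S\Theta_*y$.

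{\it Injectivity.} Let $\varphi_v$ come from $\xi=4\eta(1-x/\ell)^2\partial_x$. In the coordinate $u=1-x/\ell$, its $k$-th iterate on $[-\eta,\eta]$ is $u\mapsto u/(1+k\epsilon u)$, where $\epsilon=4\eta/\ell\le\ell$. The images of $(-\eta,\eta)$ are disjoint and lie in $(-\ell,\ell)$. The derivatives of these iterates and of their inverses grow polynomially in $k$, uniformly in $v$. Therefore
\begin{equation}
\Psi(g)_{i,n}=\prod_{k\ge0}\varphi_v^k\,g_{i,n+k}\,\varphi_v^{-k},\qquad v=w(i)+n,
\end{equation}
defines a homomorphism $\Gc_m(I\times\nn)\to\Gc(I\times\nn)$. It satisfies $\Psi(g)=g\cdot\varphi\Psi(Sg)\varphi^{-1}$ with commuting factors. So $\Psi_*y=y+\Psi_*Sy$, and $y=Sy$ forces $y=0$.

{\it Dilation.} Put $d=\eta^{1/2}$ and $N=\lfloor\eta^{-1/4}\rfloor$. Let $\varphi$ come from $\xi=N^{-1}(\log2)(d-x)\partial_x$. For $\eta$ small, the intervals $\varphi^k(-\eta,\eta)$ with $0\le k\le N$ are disjoint. On $(-\eta,\eta)$ we have $\varphi^N(x)=(x+d)/2$. With $\Xi(g)=\prod_{k<N}\varphi^kg\varphi^{-k}$ we get
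\begin{equation}
g\cdot\varphi\Xi(g)\varphi^{-1}=\Xi(g)\cdot\varphi^Ng\varphi^{-N},
\end{equation}
with commuting factors on each side. Cancelling $\Xi_*y$ gives $y=a_0y$. \eop

By (\ref{seg}), a section $(a_0^ly)_{0\le l\le m}$ of $\pi_qY$ is constant in $l$. So contraction by $2^{-m}$ also acts trivially on the classes for which it is defined.

\subsection{Subdivision of the interval}

The group $\Gc$ is too small to be stable under juxtaposition, so we return to $\Dc$ and put
\begin{equation}
D=L(B\Dc^+).
\end{equation}
Let $\Ac$ be the monoid of the embeddings $a_{l,j}(x)=2^{-l}(x+j)$ of $(-1,1)$ into itself, with $l\geq0$ and $|j|<2^l$ integers. It acts on $\Dc$ by conjugation, hence on $D$. The natural map $\iota:Y\to D$ commutes with $a_0=a_{1,0}$.

For a $\qq$-vector space $A$ and $d\ge2$, let $M(A,d)$ be the Moore space. We make it functorial in $A$ by realizing the free Lie algebra on $A$ in degree $d-1$ \cite{Q}. If $\rho$ is a finite-dimensional $\qq$-vector space with a unipotent automorphism $\theta$, we let $a_{l,j}$ act on it by $\theta^l$. Equivariant mapping spaces are always derived.

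\begin{theorem}
Let $X=M(S_\lambda V\otimes\rho,d)$, where $\lambda$ is a nonempty partition. The maps
\begin{equation}\label{two}
\Map^{\Ac}_*(X,D)\longrightarrow\Map^{a_0}_*(X,D)\longleftarrow\Map^{a_0}_*(X,Y)
\end{equation}
are equivalences. If $\lambda$ has more than one row, these spaces are contractible.
\end{theorem}

\pf The last assertion follows from the first, by Lemmas 2 and 4 and the Postnikov tower of $Y$. For the first we use the Postnikov towers of $Y$ and $D$. They are principal, since $Y$ and $D$ are pointed and simply connected. Fix $q$, and put $F=\pi_qD$ and $F_0=\pi_qY$. We must compare the equivariant groups $\Ext^*(S_\lambda V\otimes\rho,-)$ of these sheaves. Filtering $\rho$ and passing to a summand, we may replace $S_\lambda V\otimes\rho$ by $A=V^{\otimes k}$ with the trivial action.\\

{\it Step 1: parallel sums.} Work over a fixed $I$, with a depth $m\ge4$, and put $F^m=\pi_qL(B\Dc^{m+})$. By (L2), $F$ is the colimit of the $F^m$. Since $Y$ is local, contraction gives a map $a_0^m:F^m\to F_0$.

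Let $J\to I$, let $l\le m$ be a function on $J$, and let $J'$ be a set of pairs $(x,j)$ with $x\in J$ and $|j|\le\min(2^{l-1}+1,2^l-1)$. For $j$ of a fixed parity, the images of the $a_{l,j}$ are disjoint. Conjugation by $a_{l,j}$ multiplies $C^r$-norms by at most $2^{rm}$. Hence $(g_j)\mapsto\prod_ja_{l,j}g_ja_{l,j}^{-1}$, over one parity, is a homomorphism $\Dc^m(J')\to\Dc(J)$. By (L2) it induces a map on homotopy sheaves. Adding the two parities we obtain a natural map
\begin{equation}
\Pi:F^m(J')\to F(J),\qquad\mbox{written }\ \Pi(y_j)=\sum_ja_{l,j}y_j .
\end{equation}
It is compatible with finite partitions of $J'$ and with composition by elements of $\Ac$ on either side.

For $l=m$, the translation by $2^{-m}$ of $[-3/4,3/4]$ is induced by an element of $\Dc(I)$. It acts trivially on $F$, so
\begin{equation}\label{lane}
\sum_ja_{m,j}y_j=\sum_ja_{m,j+1}y_j
\end{equation}
whenever both sides are defined. For constant $y_j$ this shows that $a_{m,j}=\iota a_0^m$ on $F^m$, for $|j|\le2^{m-1}+1$. A class $\iota y$ can be written $a_{m,0}y'$ with $y'\in F^m$. Applying the last identity with the depth $m+1$, and Lemma 4, we get
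\begin{equation}\label{triv}
a\,\iota=\iota\qquad\mbox{for all }a\in\Ac .
\end{equation}

{\it Step 2: the right arrow of (\ref{two}).} We show that $\iota$ is an isomorphism on the kernel and cokernel of $1-a_0$. On $F_0$ this operator is zero. Using (\ref{sum}) define $T=\sum_{l<m}a_0^l:F^m\to F$. Then
\begin{equation}
(1-a_0)T=T(1-a_0)=1-\iota a_0^m .
\end{equation}
So an invariant class lies in $\iota F_0$, and every class is congruent to an element of $\iota F_0$ modulo the image of $1-a_0$. Conversely suppose $\iota z=(1-a_0)y$. This holds in some $F^m$, and applying $a_0^m$ gives $z=0$ in $F_0$ by Lemma 4. The case $y=0$ shows that $\iota$ is injective.\\

{\it Step 3: a resolution.} The monoid $\Ac$ is generated by $a_0$ and $a_\pm=a_{1,\pm1}$, which satisfy $a_0a_\pm=a_\pm a_\mp$. Read as rewriting rules, these two relations terminate and have no overlaps. There are $2^{l+1}-1$ irreducible words of length $l$, which is the number of the $a_{l,j}$. So this is a complete presentation, and by \cite{An} the cohomology of $\Ac$ is computed by the Fox complex $F\to F^3\to F^2$. Its second map is
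\begin{equation}
(u_0,u_+,u_-)\mapsto(u_0+a_0u_\pm-u_\pm-a_\pm u_\mp)_\pm .
\end{equation}
The kernel of the restriction to $a_0$ is given by $u_0=0$. After changing signs it is the complex
\begin{equation}
1-\beta:F^2\to F^2,\qquad\beta=\begin{pmatrix}a_0&a_+\\a_-&a_0\end{pmatrix}.
\end{equation}
It remains to prove that $1-\beta$ is bijective on $\Ext^*(A,F)^2$. Derived homomorphisms over $\Wc$ are the homotopy limit of those over the slices $\Wc/I$, so it is enough to do this on each slice.\\

{\it Step 4: the left arrow of (\ref{two}).} On $\Wc/I$ the sheaf of sets $V$ is a countable increasing union of representables, namely the sets $\{(i,a):|a|\le re^{-w(i)/r}\}$. This property passes to products, and to the free abelian sheaf on such a sheaf, which we filter by the $\ell^1$-norm. So $A$ has a resolution by free abelian sheaves on countable unions of representables. Therefore $\Ext^*(A,-)$ commutes with countably directed colimits:
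\begin{equation}
\Ext^*(A,F)=\varinjlim_m\Ext^*(A,F^m).
\end{equation}

By induction on $l\geq1$, each entry of $\beta^l$ is a sum of $a_{l,j}$ over $2^{l-1}$ consecutive values of $j$. With $N=2^{l-1}$ the ranges are
\begin{equation}
\begin{pmatrix}0\le j<N&0<j\le N\\-N\le j<0&-N<j\le0\end{pmatrix}.
\end{equation}
Thus Step 1 defines $\beta^l$ on $(F^m)^2$ as a family over $0\le l\le m$, with $\beta\beta^l=\beta^l\beta=\beta^{l+1}$. Summing over $l<m$ by (\ref{sum}) gives a map $T$ with
\begin{equation}\label{geom}
(1-\beta)T=T(1-\beta)=1-\beta^m .
\end{equation}

We claim that $\beta^m$ maps $\Ext^*(A,F^m)^2$ into the image $\mathcal E_0$ of $\Ext^*(A,F_0)^2$. Put $N=2^{m-1}$. Since $m=o(w)$, multiplication by integers between $0$ and $N$ preserves $V$. Acting on the first factor of $A$, it gives a map of sheaves $\nu(a)=((j+1)a)_{0\le j<N}$. Let $\epsilon_0$ and $\epsilon_1$ extend a family indexed by $[0,N)$ to $[0,N]$, by adding a zero at the end and at the beginning respectively. Then
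\begin{equation}\label{abel}
(a,\dots,a,0)=(\epsilon_0-\epsilon_1)\nu(a)+(0,\dots,0,Na).
\end{equation}
Passing to families indexed by $[0,N)$ or $[0,N]$ is an exact functor on sheaves. The operations in (\ref{abel}), apart from $\nu$ and multiplication by $N$, are natural in the sheaf. So we may compose (\ref{abel}) with a class $e\in\Ext^*(A,F^m)$ and then with $\Pi$. The term containing $\epsilon_0-\epsilon_1$ vanishes by (\ref{lane}), and we obtain
\begin{equation}
\Big(\sum_{s\le j<s+N}a_{m,j}\Big)\circ e=a_{m,s+N}\circ e\circ N=\iota a_0^m\circ e\circ N .
\end{equation}
This proves the claim.

By (\ref{triv}), $1-\beta$ acts on $\mathcal E_0$ as the invertible matrix $\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$. Now (\ref{geom}) gives $e=(1-\beta)Te+\beta^me$, so $1-\beta$ is onto. If $e=\beta e$, this equality holds for some depth $m$. Then $e=\beta^me\in\mathcal E_0$, and $e=0$. \eop

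\subsection{Juxtaposition}

Let $\Oc$ be the non-symmetric operad whose $r$-ary operations are the $r$-tuples of elements of $\Ac$ with disjoint images, in increasing order. Juxtaposition makes $\Dc$ an $\Oc$-algebra. The functors $B$, $(-)^+$ and $L$ preserve products, so $D$ is an $\Oc$-algebra too.

A monoid $K$ with an automorphism $\theta$ gives an $\Oc$-algebra $\res\,K$, in which the tuple $(a_{l_b,j_b})_b$ acts by $(x_b)\mapsto\prod_b\theta^{l_b}x_b$. Let $\tilde\Oc$ be the coloured version of $\Oc$. Its colours are the intervals $a(-1,1)$ for $a\in\Ac$, and its operations are the inclusions of disjoint intervals. The pull-back of $\res\,K$ to $\tilde\Oc$ does not depend on $\theta$, as one sees by applying $\theta^l$ on the colours of length $2^{1-l}$.

\begin{lemma}
\begin{itemize}
\item[i)] The functor $W\mapsto\res\,\Omega W$, on pointed simply connected spaces with an automorphism, preserves homotopy colimits. For $X$ connected, $\Oc$-maps from $\res\,\Omega\Sigma X$ are the same as pointed $\Ac$-maps from $X$.
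\item[ii)] The restriction from monoids to $\tilde\Oc$-algebras is fully faithful.
\end{itemize}
\end{lemma}

\pf This is the usual comparison between discs and little discs \cite[\S5.4.5]{L}. The free $\Oc$-algebra on an $\Ac$-space $X$ is the disjoint union over $r$ of the homotopy colimits of $X^r$ over the poset of $r$-ary operations. The products of $r$ disjoint intervals form a basis of the open simplex $\{-1<x_1<\dots<x_r<1\}$. So this poset is weakly contractible \cite[A.3.1]{L}. When $\Ac$ acts by equivalences, the free algebra is therefore $\coprod_rX^r$.

Thus $\res$ takes free monoids to free $\Oc$-algebras. It also preserves sifted colimits, hence all colimits. Part i) follows, because $\Omega$ identifies simply connected spaces with connected monoids, and $\Omega\Sigma X$ is the free monoid on the pointed space $X$.

The same argument applies to $\tilde\Oc$. Since the poset of colours is contractible, restriction is an equivalence on maps out of a free monoid. By colimits this extends to any monoid. \eop

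Part i) is natural, so it holds for presheaves as well.

\section{Application to the circle}

We now need a first class to which the preceding machinery applies. As in Thurston's examples \cite{T1}, it comes from rotations of the hyperbolic plane. Throughout this section $F=\pi_2Y=H_2(\Gc)$.

\subsection{Cutting the circle}

The kernel of (\ref{ext}) is a product of two perfect groups. So $H_2(E)\to H_2(\bar\Hc(I))$ is onto, and its kernel is generated by the $H_2$ of the two factors.

Contraction by $2^{-m}$, for a sufficiently slow depth $m$, gives a natural map $H_2(\bar\Dc_\rr)\to\bar F$. It does not depend on $m$, by the remark after Lemma 4. It is invariant under fixed translations, which become inner after contraction. Hence $i_{1*}-i_{0*}$ induces a natural homomorphism
\begin{equation}
\tau_0:H_2(\bar\Hc)\to\bar F .
\end{equation}
The cocycle (\ref{bott}) gives a map $c:F\to\Rc$, and $c\,\tau_0$ is the same cocycle integrated over the circle.

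Let $\tau$ be the sum of the conjugates of $\tau_0$ by the four rotations $R_{j/4}$. Push out the universal central extension of $\bar\Hc$ along $\tau$, and divide by the elements of order $2$ in $\bar F$. We get a natural central extension $\hat\Hc$ of $\bar\Hc$ by $Z=\bar F/\bar F[2]$. The rotation $R_{1/4}$ acts on it, trivially on $Z$.

For $j=1,2$, let $PSL_2(\rr)$ act locally on $\rr/\zz$ through the $j$-fold cover of the projective line. Pulling back $\hat\Hc$ gives two central extensions $\hat\Sc_j$ of $\bar\Sc$. A rotation of the hyperbolic plane by the angle $2\pi\vartheta$, about the base point $o$, acts as $R_{\vartheta/j}$.

\subsection{Hyperbolic triangles}

Fix $j$. Conjugation by the half-turn $w_o$ lifts to an involution $\hat w_o$ of $\hat\Sc_j$ which is trivial on $Z$. We adjoin it to the group. For a fixed $X\in\mathfrak{sl}_2$, the commutator of the lifts of $e^{aX}$ and $e^{bX}$ is a map of sheaves $\Lambda^2V\to\bar F$. It vanishes by Lemma 2.

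We consider configurations depending analytically on $t=2^{-n/2}$, as germs over $\nn$. All points tend to $o$, and all lines tend to lines through $o$. After rescaling by $1/t$ they have Euclidean limits. Each such line is the image of a fixed one under an element of $\bar\Sc(\nn)$, so lifts of translations along it commute.

A half-turn $w_p$ is conjugate to $w_o$, so it has an involutive lift before we divide by $\bar F[2]$. The image $\hat w_p$ of this lift is unique. If $p,q,r$ are collinear, then $w_pw_qw_r$ is a half-turn $w_s$. The square of the product of the three lifts is a commutator of two lifted translations along the line, hence trivial. Therefore
\begin{equation}\label{coll}
\hat w_p\hat w_q\hat w_r=\hat w_s .
\end{equation}

Write $PQ$ for the midpoint of $P$ and $Q$. The element $\hat w_{PQ}\hat w_P=\hat w_Q\hat w_{PQ}$ lifts the transvection from $P$ to $Q$. By (\ref{coll}) these lifts are multiplicative along a line. Their product around a triangle $oAB$ is
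\begin{equation}
\hat r(A,B)=\hat w_{oB}\,\hat w_{AB}\,\hat w_{oA}\,\hat w_o .
\end{equation}
It lifts the holonomy of the triangle, which is the rotation about $o$ by the signed area. It has two properties.
\begin{itemize}
\item[a)] If $C$ lies on the line through $A$ and $B$, then $\hat r(A,B)=\hat r(C,B)\,\hat r(A,C)$.
\item[b)] If two triangles have the same signed area and nondegenerate Euclidean limits, and share their first or their second vertex, then they have the same $\hat r$.
\end{itemize}
Property a) is the multiplicativity along lines. For b), suppose that $A$ is shared. Then $w_{oB}w_{AB}=w_{oB'}w_{AB'}$ is a nontrivial translation. The four midpoints lie on its axis, and (\ref{coll}) applies. The other case is the same.

Property b) extends to triangles $(A,B)$ and $(A',B')$ of equal area for which the limits of $A$ and $A'$ are linearly independent. Indeed the implicit function theorem gives a point $X$ such that $(A,X)$ and $(A',X)$ both have that area. The same holds if the limits of $B$ and $B'$ are independent.

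Let $(A_n,B_n)$ be the isosceles right triangle of area $2^{-n}$ on two fixed axes through $o$, and let $C_n$ be the midpoint of its hypotenuse. By the extended property b), both $(A_n,C_n)$ and $(C_n,B_n)$ have the same $\hat r$ as $(A_{n+1},B_{n+1})$. Writing $\hat r^{(j)}_n=\hat r(A_n,B_n)\in\hat\Sc_j$, property a) gives
\begin{equation}
\hat r^{(j)}_n=\big(\hat r^{(j)}_{n+1}\big)^2 .
\end{equation}
In $\hat\Hc(\nn)$, the elements $\hat r^{(2)}_n$ and $\hat r^{(1)}_{n+1}$ lift the same rotation of the circle. Their quotient is thus an element $\zeta\in Z(\nn)$ satisfying $\zeta=2S\zeta$.

\subsection{Non-triviality}

Pushing out along $c$ turns $\hat\Hc$ into the group of families in the Bott-Virasoro extension, with cocycle $4c$. Over each of the two local copies of $PSL_2(\rr)$ this extension splits. The splitting is unique because $\bar\Sc$ is perfect, so it commutes with the half-turn. Hence $\hat r^{(j)}$ is the value of the $j$-th splitting on a rotation.

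The Lie algebra cocycle is a nonzero multiple of $\int u'v''$. For $u=\cos2\pi jx$ and $v=\sin2\pi jx$ we have
\begin{equation}
uv'-vu'=2\pi j,\qquad\int_0^1u'v''\,dx=\tfrac12(2\pi j)^3 .
\end{equation}
So the $j$-th splitting lifts $\partial_x$ with a central component proportional to $j^2$. The two splittings differ, and $c(\zeta_n)$ is a nonzero constant multiple of $2^{-n}$.

The element $2\zeta$ defines a class in $\bar F(\nn)$ satisfying the same relation. Represent it on $\{n\ge v\}$, and extend it to smaller $n$ by repeated doubling. We get $\xi\in F(\nn)$ with $\xi=2S\xi$. By Lemma 2, $\xi$ defines a homomorphism $V\to F$. By the same lemma, applied to $\Rc$, the composite with $c$ is multiplication by a constant. We have obtained

\begin{theorem}
There is a homomorphism of sheaves $\xi:V\to\pi_2Y$ such that $c\circ\xi$ is multiplication by a nonzero real number.
\end{theorem}

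\subsection{Construction of the section}

The set $H=[M(V,2),Y]$ of pointed homotopy classes is an abelian group, since $M(-,2)$ takes direct sums to wedges. By Lemma 2 i) the groups $\Ext^p(V,\pi_qY)$ vanish for $p\ge2$. The Postnikov tower of $Y$ then gives an exact sequence
\begin{equation}
\Ext^1(V,\pi_3Y)\to H\to\Hom(V,\pi_2Y)\to0 .
\end{equation}
Lift $\xi$ to $f\in H$. By Lemma 4, $a_0$ is trivial on both ends of the sequence, so $(a_0-1)^2f=0$.

Let $\rho$ have the basis $x,y$, with $\theta x=x+y$ and $\theta y=y$. The pair $(f,(a_0-1)f)$ is a class of maps $M(V\otimes\rho,2)\to Y$ which intertwines $\theta$ and $a_0$. By Theorem 3 it comes from an $\Ac$-equivariant map to $D$. By Lemma 5 this is a map of $\Oc$-algebras
\begin{equation}\label{start}
\res\,\Omega W_1(V)\to D,\qquad W_1(V)=M(V\otimes\rho,3).
\end{equation}

Let $\mathfrak f=\bigoplus_k\mathfrak f_k$ be the free Lie algebra on $\rho$, placed in degree $2$ and graded by word length. For a $\qq$-vector space $A$, consider the graded Lie algebra with zero differential
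\begin{equation}
\mathfrak w(A)=\bigoplus_{k\ge1}\mathfrak f_k\otimes S^kA .
\end{equation}
Let $W(A)$ be the corresponding rational space \cite{Q}. It is functorial in $A$ and carries the automorphism $\theta$. The subspace $x\otimes A$ is an abelian subalgebra, which gives a map $K(A,3)\to W(A)$.

Polynomial functors of $A$ with an algebraic action of $GL(\rho)$ form a semisimple category. So $\mathfrak w(A)$ has a minimal free model which is natural in $A$ and equivariant. Its generators of weight $k$ form a finite sum of terms $S_\lambda A\otimes\rho'$, with $|\lambda|=k$ and $\theta$ unipotent on $\rho'$. For $A=\qq$ the algebra $\mathfrak w(A)=\mathfrak f$ is free, so there are no generators of weight $k\ge2$. Hence for $k\geq2$ every $\lambda$ that occurs has more than one row.

Filtering by weight, $W(A)$ is the colimit of a sequence $W_k(A)$ with natural equivariant cofibrations
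\begin{equation}
\Sigma X_k(A)\to W_{k-1}(A)\to W_k(A),\qquad k\ge2 .
\end{equation}
Here $X_k(A)$ is a finite wedge of spaces $M(S_\lambda A\otimes\rho',d)$, with $d\ge3$ and $\lambda$ of more than one row. Take $A=V$. By Lemma 5, the obstruction to extending (\ref{start}) from $W_{k-1}(V)$ to $W_k(V)$ is a component of $\Map^\Ac_*(X_k(V),D)$. This space is contractible by Theorem 3. So (\ref{start}) extends to a map of $\Oc$-algebras $\res\,\Omega W(V)\to D$.

Now evaluate at the point. We have $V(*)=\rr$, and $D(*)=BG_{(-1,1)}^+$ by (L1). Pull back to $\tilde\Oc$ and compose with Mather's map (\ref{mather}), which factors through the plus construction. We obtain a map of $\tilde\Oc$-algebras between the restrictions of the monoids $\Omega W(\rr)$ and $\Omega\BB$. By Lemma 5 ii) it comes from a map of monoids. Delooping, we get
\begin{equation}
K(\rr,3)\to W(\rr)\to\BB\xrightarrow{\ gv\ }K(\rr,3).
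\end{equation}
On $\pi_3=\rr$ the composite is a nonzero multiple of $c\circ\xi$. By Theorem 4 it is an isomorphism. The composite is therefore a homotopy equivalence, and precomposing with its inverse gives the section $s$. This proves Theorem 1.

\begin{thebibliography}{99}

\bibitem{An} Anick D.: On the homology of associative algebras, {\it Trans. Amer. Math. Soc.} {\bf 296} (1986) 641-659.

\bibitem{Bo} Bott R.: On some formulas for the characteristic classes of group-actions, Lecture Notes in Math. {\bf 652}, Springer (1978) 25-61.

\bibitem{CS} Clausen D., Scholze P.: {\it Analytic stacks}, lecture course, IH\'ES and Bonn (2023-2024).

\bibitem{C} Connes A.: {\it Noncommutative geometry}, Academic Press (1994).

\bibitem{CM} Connes A., Moscovici H.: Hopf algebras, cyclic cohomology and the transverse index theorem, {\it Comm. Math. Phys.} {\bf 198} (1998) 199-246.

\bibitem{HT} Haller S., Teichmann J.: Smooth perfectness through decomposition of diffeomorphisms into fiber preserving ones, {\it Ann. Global Anal. Geom.} {\bf 23} (2003) 53-63.

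\bibitem{He} Herman M.: Simplicit\'e du groupe des diff\'eomorphismes de classe $C^\infty$, isotopes \`a l'identit\'e, du tore de dimension $n$, {\it C. R. Acad. Sci. Paris} {\bf 273} (1971) 232-234.

\bibitem{KMM} Kitano T., Mitsumatsu Y., Morita S.: Real analytic lift of foliations of Thurston and Tsuboi, arXiv:2606.01017.

\bibitem{K} Kotschick D.: Godbillon-Vey invariants for families of foliations, {\it Fields Inst. Commun.} {\bf 35} (2003) 131-144.

\bibitem{L} Lurie J.: {\it Higher algebra} (2017).

\bibitem{Ma} Mather J.: Integrability in codimension 1, {\it Comment. Math. Helv.} {\bf 48} (1973) 195-233.

\bibitem{MV} Morel F., Voevodsky V.: $\mathbb A^1$-homotopy theory of schemes, {\it Publ. Math. IH\'ES} {\bf 90} (1999) 45-143.

\bibitem{Mo} Morita S.: Discontinuous invariants of foliations, {\it Adv. Stud. Pure Math.} {\bf 5} (1985) 169-193.

\bibitem{P} Perrot D.: On the topological interpretation of gravitational anomalies, arXiv:math-ph/0006003.

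\bibitem{Q} Quillen D.: Rational homotopy theory, {\it Ann. of Math.} {\bf 90} (1969) 205-295.

\bibitem{Se} Segal G.: Classifying spaces related to foliations, {\it Topology} {\bf 17} (1978) 367-382.

\bibitem{T1} Thurston W.: Noncobordant foliations of $S^3$, {\it Bull. Amer. Math. Soc.} {\bf 78} (1972) 511-514.

\bibitem{T2} Thurston W.: Foliations and groups of diffeomorphisms, {\it Bull. Amer. Math. Soc.} {\bf 80} (1974) 304-307.

\bibitem{T3} Thurston W.: Existence of codimension-one foliations, {\it Ann. of Math.} {\bf 104} (1976) 249-268.

\bibitem{Ts} Tsuboi T.: Rationality of piecewise linear foliations and homology of the group of piecewise linear homeomorphisms, {\it Enseign. Math.} {\bf 38} (1992) 329-344.

\end{thebibliography}
\end{document}
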